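# Global stability of vortex sheets and free surfaces in three-dimensional incompressible elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li, Wang and Zhang proved local well-posedness for vortex sheets and free surfaces in three-dimensional incompressible neo-Hookean elastodynamics. We prove global existence, decay and scattering for small localized perturbations of flat static states, without viscosity, surface tension, irrotationality or a Taylor sign condition. For one phase, we treat every constant state satisfying their stability condition. For several phases, the densities are arbitrary and the background wave speeds agree. The depth may be finite or infinite. Our estimates use no regularity across the layers, so any number of vortex sheets is allowed.

## 1. Introduction

The velocity $\mathbf u$, the columns $\mathbf F_j$ of the deformation tensor, and the pressure $P$ satisfy

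$$
\begin{gathered}
\rho(\partial_t\mathbf u+\mathbf u\cdot\nabla \mathbf u)+\nabla P=\rho\sum_{j=1}^3\mathbf F_j\cdot\nabla\mathbf F_j,\\
\partial_t\mathbf F_j+\mathbf u\cdot\nabla\mathbf F_j=\mathbf F_j\cdot\nabla\mathbf u,\qquad \operatorname{div}\mathbf u=\operatorname{div}\mathbf F_j=0 .
\end{gathered}\tag{1}
$$

Interfaces, free surfaces and rigid walls are material surfaces to which the $\mathbf F_j$ are tangent. The pressure is continuous across an interface and vanishes on a free surface.

**Known results.** Li, Wang and Zhang [13] proved local well-posedness for one and two phases. For one phase their stability condition is $\operatorname{rank}\mathbf F=2$ on the surface. The local theory has also been developed under the Taylor sign condition [9, 10], under mixed conditions [8, 14], and with surface tension [7].

Global small solutions are known when there is no boundary. See Ebin [5] and Sideris–Thomases [15] in three dimensions, Lei [12] and Wang [16] in two, and Zhang–Zhou [18] in critical spaces. With a free boundary, they are known in the presence of viscosity [17].

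The closest results without dissipation are those of Cai–Lei [4] and Cai [3]. They prove global stability of current-vortex sheets and plasma–vacuum interfaces in *two-dimensional* ideal MHD, near a static state with constant magnetic field. Their mechanism is the separation of one-dimensional Alfvén waves.

**What is new.** We prove global nonlinear stability for (1) in three dimensions. To our knowledge, this is the first global stability theorem for a static state of a three-dimensional incompressible free boundary problem with vorticity and without dissipation.

Waves here travel in all horizontal directions and decay only like $t^{-1/2}$. The nonlinearity is quadratic and nonlocal, and the phases slide past each other. We write (1) as a family of two-dimensional wave systems, one on each material leaf, coupled through the pressure. This system satisfies the null condition to all orders and contains no vertical derivative of the horizontal displacement. Thus a vortex sheet is only a discontinuity in a parameter.

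We use Alinhac's ghost weight [2] and the Klainerman–Sideris identities [11]. Our coordinates are analogous to isopycnal coordinates for stratified fluids (see [6]). The importance of null structure in the pressure is known from [12].

## 2. Formulation and main theorem

### 2.1. Equilibria and coordinates

Let $I\subset\mathbb R$ be any open interval and $\Sigma=\mathbb R^2\times I$. Declare each finite endpoint of $I$ to be *rigid* or *free*. Let $\rho(z)>0$ satisfy $\rho,1/\rho\in L^\infty(I)$. Our equilibria are

$$
\mathbf u=0,\quad P=0,\quad \mathbf F_j=(\bar F_j(z),0),\qquad \sum_j\bar F_j\otimes\bar F_j=M,
$$

where $M$ is a constant positive definite $2\times2$ matrix.

As in [12, 15], we require $\mathbf F$ to come from a deformation. That is, for a volume-preserving map $X(t,y,z)$,

$$
\mathbf u\circ X=\partial_tX,\qquad \mathbf F_j\circ X=\bar F_j\cdot\nabla_yX .
$$

The horizontal part $X^h$ may jump in $z$. System (1) becomes $\rho(\partial_t^2-M^{bd}\partial_{y^b}\partial_{y^d})X+(\nabla P)\circ X=0$. Applying $M^{-1/2}$ to both $y$ and $X^h$ gives

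$$
\varrho\,(\partial_t^2-\Delta_y)X+(\nabla P)\circ X=0,\qquad \varrho(z)=\rho(z)\operatorname{diag}(M,1).\tag{2}
$$

On each leaf $z=\text{const}$, use $x=X^h$ as the coordinate. Set

$$
U(t,x,z)=(\phi,\eta)=X-(y,z)\in\mathbb R^2\times\mathbb R,\qquad p(t,x,z)=P(t,x,z+\eta).
$$

Thus $y=x-\phi$, and the leaf is the graph of $z+\eta$.

Write $\partial=(\partial_t,\partial_1,\partial_2)$, $\nabla=(\nabla_x,\partial_z)$ and $\Box=m^{\mu\nu}\partial_\mu\partial_\nu=\partial_t^2-\Delta_x$. Greek indices run over $0,1,2$, and $b,d$ over $1,2$. Put

$$
J=\det(\mathrm{Id}-\nabla_x\phi),\qquad c=J(\mathrm{Id}-\nabla_x\phi)^{-1},\qquad B=\operatorname{diag}(c,1).
$$

The matrix $c$ is affine in $\nabla_x\phi$, and $\partial_bc_{bd}=0$. Preservation of volume means $1+\partial_z\eta=J$.

Define $\mathsf T$ by $\mathsf T^{-1}v=v-(v^h\cdot\nabla_x)U$. By the chain rule, the $(t,y)$-derivatives of $X-(y,z)$ are $\mathsf T\partial_\mu U$. Likewise, a variation $\delta U$ at fixed $x$ corresponds to $\delta X=\mathsf T\delta U$. The wave action on a leaf therefore has density

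$$
L(z,\partial U)=\tfrac12J\,m^{\mu\nu}\,\mathsf T\partial_\mu U\cdot\varrho\,\mathsf T\partial_\nu U .
$$

Computing its first variation in both coordinate systems gives

$$
J\mathsf T^\top\varrho(\partial_t^2-\Delta_y)X=\partial_\mu(L_{\partial_\mu U})=a^{\mu\nu}(z,\partial U)\partial_\mu\partial_\nu U .
$$

Here $a^{\mu\nu}=a^{\nu\mu}$ is the symmetrized Hessian of $L$, and each $a^{\mu\nu}$ is a symmetric matrix. The chain rule also gives $J\mathsf T^\top\nabla P=B^\top\nabla p$.

Let $\mathcal G$ be the $L^2(\Sigma)$ closure of the gradients of functions in $C_c^\infty(\overline\Sigma)$ that vanish near the free ends. Its elements are gradients of functions vanishing at the free ends. The space $\mathcal S=\mathcal G^\perp$ consists of the divergence-free fields with zero normal trace at the rigid ends. The problem is now

$$
\begin{gathered}
a^{\mu\nu}(z,\partial U)\partial_\mu\partial_\nu U+B^\top q=0,\qquad q=\nabla p\in\mathcal G,\\
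1+\partial_z\eta=J,\qquad \eta=0\ \text{ at rigid ends}.
\end{gathered}\tag{3}
$$

The interface conditions are encoded in the continuity of $\eta$ and $p$ in $z$. Differentiating the constraint gives

$$
B\partial_\mu U\in\mathcal S.\tag{4}
$$

Write $a^{\mu\nu}=m^{\mu\nu}\varrho+h^{\mu\nu}$, so that $h^{\mu\nu}(z,0)=0$. If $m^{\mu\nu}\xi_\mu\xi_\nu=0$, then $L(z,\xi\otimes v)=0$ for all small $v$. Differentiating twice in $v$ gives the **null condition**

$$
h^{\mu\nu}(z,\xi\otimes v)\,\xi_\mu\xi_\nu=0 .\tag{5}
$$

### 2.2. The theorem

For a space $Y$ of functions on $\mathbb R^2$, put $[Y]=L^2(I;Y)\cap L^\infty(I;Y)$. Data $(U,\partial_tU)|_{t=0}=(U^{\rm in},W^{\rm in})$ are *admissible* if $U^{\rm in}$ satisfies the second line of (3) and $BW^{\rm in}\in\mathcal S$.

In the normalized variables, $B\partial_tU=(J\mathbf u^h,\mathbf u^3-\mathbf u^h\cdot\nabla_x\eta)$. So the last condition is the usual one: the velocity is divergence-free, is tangent to the walls, and has no normal jumps. Set

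$$
\varepsilon_k=\sum_{|\alpha|\le k}\big\|\langle x\rangle^{|\alpha|+1}\nabla_x^\alpha(U^{\rm in},W^{\rm in})\big\|_{[L^2]} .
$$

**Theorem.** *There are $\varepsilon_*,C>0$, depending only on $I$, $M$ and the bounds on $\rho$, with the following property. Suppose the data are admissible, every $\varepsilon_k$ is finite, and $\varepsilon:=\varepsilon_{120}\le\varepsilon_*$. Then (3) has a unique global regular solution (as defined in §2.3), and:*

*(a) For all $t\ge0$,*
$$
\|\partial U\|_{[H^{60}]}+\langle t\rangle^{1/2}\|\partial U\|_{L^\infty}\le C\varepsilon,\qquad \|\nabla p\|_{[H^{60}]}\le C\varepsilon^2\langle t\rangle^{-19/18}.
$$

*(b) There is $U^\infty$ with $\Box U^\infty=0$ and $\partial_\mu U^\infty\in\mathcal S$ such that*
$$
\|\partial(U-U^\infty)\|_{[H^{60}]}\le C\varepsilon^2\langle t\rangle^{-1/18}.
$$

*(c) Suppose $\rho$ is constant on an open interval $I'\subset I$, and all $(x,z)$-derivatives of the data lie in $L^\infty(I';L^2)$. Then $U$ and $\nabla p$ are smooth on $[0,\infty)\times\mathbb R^2\times I'$, up to the boundary.*

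**Corollary.** *Consider either problem of [13], with horizontal domain $\mathbb R^2$:*

- *Vortex sheet: $I=(-1,1)$ with rigid ends, any densities $\rho^\pm>0$, and constant $\bar F^\pm$ with the same $M$.*
- *Free surface: $I=(-1,0)$ with rigid bottom and free top, constant density, and any constant $\bar F$ of rank two.*

*For data as in the Theorem that satisfy the hypothesis of (c) in each phase, (1) has a global solution that is smooth up to the moving surface in each phase. The surface remains the graph of a function $f$, and*
$$
\|(\mathbf u,\mathbf F-\bar{\mathbf F})\|_{L^\infty}+\|f\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-1/2}.
$$

For example, take $U^{\rm in}=0$ and any small, compactly supported, layerwise smooth $W^{\rm in}\in\mathcal S$. It may have bulk vorticity and tangential jumps. By (b), the $L^2$ norm of the jump of $\partial U$ changes by only $O(\varepsilon^2)$, so a sheet of strength comparable to $\varepsilon$ persists forever.

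As in [4], the *background* has no velocity jump. We make no claim for backgrounds with different velocities or different $M$ in the two phases. In the analogous MHD setting, surface waves have a resonant quadratic self-interaction [1], so we do not expect (b) there. We have not optimized the number of derivatives.

### 2.3. Notation

Let $r=|x|$, $\Omega=x_1\partial_2-x_2\partial_1$ and $S=t\partial_t+x\cdot\nabla_x$. We use the two families

$$
\Gamma\in\{\partial_t,\partial_1,\partial_2,\Omega,S\},\qquad \Lambda\in\{\partial_1,\partial_2,\Omega,x\cdot\nabla_x\}.
$$

Define the lists

$$
u_k=(\Gamma^\alpha u)_{|\alpha|\le k},\qquad u_k^+=(u_k,\nabla_xu_k),\qquad u_k^*=(u_k,\partial u_k).
$$

Let $\mathcal H=L^2\cap\dot H^{-1/3}(\mathbb R^2)$. By Sobolev embedding, $L^{3/2}\cap L^2\subset\mathcal H$.

Let $Y^k=\{f:\Lambda^\alpha f\in L^2(\mathbb R^2),\ |\alpha|\le k\}$ and $\mathcal X^k=L^2_zY^k\cap L^\infty_zY^{k-2}$, with norm $\|\cdot\|_k$. Then $\|\Lambda^\alpha f\|_{L^\infty}\lesssim\|f\|_{|\alpha|+4}$. Consequently, for $k\ge16$, $\mathcal X^k$ is an algebra, and products and smooth compositions obey estimates that are linear in the highest norm.

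Fix a small $\delta_0$ so that, for $|\partial U|\le2\delta_0$, we have $|\nabla_x\phi|\le\frac12$ and the matrices $a^{00}$ and $(-a^{bd})$ are uniformly positive. A solution is *regular* if $\|\partial U\|_{L^\infty}<\delta_0$ and $\partial U,q$ are smooth in time with values in every $\mathcal X^k$.

## 3. The pressure

If $q\in\mathcal G$ and $v\in\mathcal S$, then $\partial_zq^h=\nabla_xq^3$ and $\partial_zv^3=-\operatorname{div}_xv^h$. The Sobolev inequality in $z$ gives

$$
\|q^h\|_{L^\infty_zY^{j-1}}\lesssim\|q\|_{L^2_zY^j},\qquad \|v^3\|_{L^\infty_zY^{j-1}}\lesssim\|v\|_{L^2_zY^j}.\tag{6}
$$

The same holds with $\Gamma$ in place of $\Lambda$, and with $\mathcal H$ in place of $L^2(\mathbb R^2)$.

**Lemma 1.** *Let $\sigma=\varrho^{-1}+\tilde\sigma$ be symmetric and uniformly positive, with $\tilde\sigma\in\mathcal X^k$ and $k\ge16$. Every $R\in L^2(\Sigma)$ has a unique decomposition $R=\sigma q+v$ with $q\in\mathcal G$ and $v\in\mathcal S$. With constants depending on $\|\tilde\sigma\|_{k-1}$ and the lower bound for $\sigma$,*

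$$
\begin{aligned}
\|(q,v)\|_{L^2_zY^k}&\lesssim\|R\|_{L^2_zY^k}+\|\tilde\sigma\|_k\|R\|_8,\\
\|(q,v)\|_k&\lesssim\|R\|_k+\|\tilde\sigma\|_k\|R\|_8 .
\end{aligned}\tag{7}
$$

*The map $(\tilde\sigma,R)\mapsto q$ is smooth in $\mathcal X^k$. If $\tilde\sigma=0$ and $R$ depends on time, then for every $n\ge0$,*

$$
\|q_n\|_{L^2(\Sigma)}\lesssim\|R_n\|_{L^2(\Sigma)},\qquad \|q_n\|_{[\mathcal H]}\lesssim\|R_{n+1}\|_{[\mathcal H]} .\tag{8}
$$

*Proof.* The Lax–Milgram theorem on $\mathcal G$ gives the decomposition and its $L^2$ bound.

The flow of $\Lambda$ is affine in $x$ and fixes $z$. Acting on one-forms it preserves $\mathcal G$, and acting on vector fields it preserves $\mathcal S$. The generators of these actions are $\Lambda+C_1$ and $\Lambda+C_2$, with constant matrices $C_i$. Hence

$$
\sigma(\Lambda+C_1)q+(\Lambda+C_2)v=\Lambda R-(\Lambda\sigma)q+\sigma C_1q+C_2v
$$

is a decomposition of the same kind. Difference quotients along the flow justify this differentiation. Iterating gives $L^2_zY^j$ bounds. The $L^\infty_z$ bounds follow from (6) and

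$$
\sigma^{33}q^3=R^3-v^3-\sigma^{3b}q^b .
$$

Up to order $8$, all derivatives of $\sigma$ that occur are bounded, so $\|(q,v)\|_8\lesssim\|R\|_8$. At higher order, consider a product $\Lambda^\alpha\sigma\,\Lambda^\beta q$ with $|\alpha|+|\beta|\le k$. If $|\alpha|\le k-5$, the first factor is bounded. Otherwise $|\beta|\le4$, and the second factor is bounded by $C\|R\|_8$. This proves (7).

Thus $(q,v)\mapsto\sigma q+v$ is an isomorphism from $(\mathcal G\cap\mathcal X^k)\times(\mathcal S\cap\mathcal X^k)$ onto $\mathcal X^k$. It is affine in $\tilde\sigma$, so its inverse is smooth in $\tilde\sigma$.

When $\tilde\sigma=0$, the decomposition commutes with $\partial_t$ and with Fourier multipliers in $x$. It is therefore bounded on $L^2_z\mathcal H$, and the same induction proves (8). ∎

We also record the cancellation that prevents a loss of derivatives. Suppose $BW\in\mathcal S$, and let $Z$ be a differential operator in $(t,x)$ with coefficients independent of $z$. Since $\partial_bc_{bd}=0$ and $[Z,\partial_z]=0$,

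$$
\operatorname{div}(BZW)=[c_{bd}\partial_b,Z]W^d .\tag{9}
$$

Moreover, $(BZW)^3=ZW^3$ vanishes at the rigid ends.

## 4. Local existence

**Proposition 2.** *Let the data be admissible, with $\partial U(0)\in\bigcap_k\mathcal X^k$ and $\|\partial U(0)\|_{L^\infty}\le\delta_0/2$. There is a unique regular solution on a time interval whose length depends only on an upper bound for $\|\partial U(0)\|_{21}$. It satisfies $\partial_t\partial U=\mathcal F(\partial U)$, where $\mathcal F(0)=0$ and $\mathcal F$ is smooth from a neighborhood of zero in $\mathcal X^{k+1}$ to $\mathcal X^k$ for $k\ge16$.*

*Proof.* **Approximation.** For $\mathsf u=(W,\mathsf v)=(\partial_tU,\nabla_xU)$, the equations are

$$
a^{00}\partial_tW+2a^{0b}\partial_bW+a^{bd}\partial_b\mathsf v_d=-B^\top q,\qquad -a^{bd}(\partial_t\mathsf v_d-\partial_dW)=0 .
$$

Replace $\partial_b$ by $\partial_b^\kappa=(1-\kappa\Delta_x)^{-1}\partial_b$, where $0<\kappa\le1$. This gives

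$$
\mathsf A^0\partial_t\mathsf u+\mathsf A^b\partial_b^\kappa\mathsf u=-(B^\top q,0),\tag{10}
$$

with symmetric matrices $\mathsf A^\mu(z,\mathsf u)$, $\mathsf A^0>0$ and $B=B(\mathsf v)$. We keep the original data.

By (10), $\partial_t(BW)=R-\sigma q$. Here $\sigma=B(a^{00})^{-1}B^\top$, and $R$ is linear in $\nabla_x^\kappa\mathsf u$ with coefficients smooth in $\mathsf u$. Use Lemma 1 to choose $q\in\mathcal G$ so that $\partial_t(BW)\in\mathcal S$.

Then (10) is a smooth ODE in each $\mathcal X^k$, $k\ge16$. Its lifespan is independent of $k$, because (7) is linear in the highest norms. Along the solution, $BW\in\mathcal S$ and $\mathsf v$ remains a horizontal gradient. Hence (9) applies.

**Uniform bounds.** For $k\ge20$, put $\mathcal E_k=\|\mathsf u\|_k+\|\nabla_x\mathsf u\|_{L^2_zY^k}$. Constants may now depend on $\|\mathsf u\|_{k-1}$, but not on $\kappa$. By (6) and (7), $\|q\|_{k-2}\lesssim1$ and

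$$
\|q\|_{L^2_zY^k}+\|q\|_{L^\infty_zY^{k-3}}+\|(q^h,W^3)\|_{L^\infty_zY^{k-1}}\lesssim\mathcal E_k .\tag{11}
$$

The operator $\partial_b^\kappa$ is skew-adjoint. Its kernel has a uniformly bounded first absolute moment, so $\|[\partial_b^\kappa,\mathsf A]\|_{L^2\to L^2}\lesssim\|\nabla_x\mathsf A\|_{L^\infty}$. Its iterated commutators with $\Lambda$ are uniformly bounded multipliers times $\nabla_x^\kappa$.

Divide (10) by $\mathsf A^0$, apply $Z$, and pair with $\mathsf A^0Z\mathsf u$, in each of the three cases below. By the product estimates and (11), all error terms are $O(\mathcal E_k^2)$, except possibly $\int Zq\cdot BZW$. We bound that term as follows.

1. Let $Z=\Lambda^\alpha$ with $|\alpha|\le k$, and integrate over $\Sigma$. Use (11) directly.
2. Let $Z=\partial_b\Lambda^\alpha$ with $|\alpha|\le k$, and integrate over $\Sigma$. Both $Zp$ and $Zq-\nabla Zp$ are $O(\mathcal E_k)$ in $L^2$. Integrate $\nabla Zp$ by parts. There is no boundary term, and the right side of (9) is $O(\mathcal E_k)$ in $L^2$.
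3. Let $Z=\Lambda^\alpha$ with $|\alpha|\le k-2$, and integrate over one leaf. For $q^h$, use (11). In $\int Zq^3\,ZW^3dx$, move one $\Lambda$ onto $W^3$ if $\alpha\ne0$, and then use (11).

It follows that

$$
\mathcal E_k(t)^2\le C\mathcal E_k(0)^2+\int_0^tC(\|\mathsf u\|_{k-1})\,\mathcal E_k^2\,ds .
$$

The case $k=20$ gives a uniform time interval. Since $\partial_t\mathsf u$ is bounded, we can also keep $\|\mathsf u\|_{L^\infty}\le3\delta_0/4$ there. Induction bounds every $\mathcal E_k$ on the same interval.

**Convergence and uniqueness.** Let $\mathsf u,\mathsf u'$ correspond to $\kappa,\kappa'$, and put $\zeta=\|\mathsf u-\mathsf u'\|_{L^2_zH^1_x}+|\kappa-\kappa'|$. Subtracting the two decompositions gives $\|q-q'\|_{L^2}\lesssim\zeta$. Subtracting the two constraints gives

$$
\operatorname{div}\big(B(W-W')\big)=-(c-c')_{bd}\,\partial_bW'^d .
$$

Hence $\|\operatorname{div}(B\partial_b(W-W'))\|_{L^2}\lesssim\zeta$. Cases 1 and 2 with $\alpha=0$, applied to the difference, yield $\zeta(t)^2\lesssim|\kappa-\kappa'|^2+\int_0^t\zeta^2$.

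So the approximations converge as $\kappa\to0$. The limit is Lipschitz in time in every $\mathcal X^k$, by the uniform bounds. It solves (10) with $\kappa=0$, which defines $\mathcal F$ and implies smoothness in time. Setting $U=U^{\rm in}+\int_0^tW$ solves (3), since $BW\in\mathcal S$ propagates the constraints. The difference estimate with $\kappa=\kappa'=0$ proves uniqueness. ∎

## 5. Decay and null forms on a leaf

Put $\omega=x/r$, $\xi=(-1,\omega)$ and $G_\mu=\partial_\mu+\xi_\mu\partial_t$, so that $G_0=0$. Let $\mathcal C=\{t/2\le r\le2t\}$ for $t\ge2$, and $\mathcal C=\emptyset$ for $t<2$. Define

$$
\bar\partial u=\begin{cases}|Gu|+t^{-1}|\partial u|&\text{in }\mathcal C,\\ |\partial u|&\text{outside }\mathcal C,\end{cases}
\qquad \mathcal N(u,v)=\bar\partial u\,|\partial v|+|\partial u|\,\bar\partial v .
$$

**Lemma 3.** *At a fixed time, let $A[u]=\|\partial u_3\|_{\mathcal H}+\langle t\rangle\|\Box u_3\|_{\mathcal H}$. Then*

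$$
|\partial u|\lesssim t^{-1/2}\langle t-r\rangle^{-5/6}A[u],\qquad \bar\partial u\lesssim t^{-4/3}A[u]\qquad\text{in }\mathcal C,\tag{12}
$$

$$
\|\partial u\|_{L^\infty(\mathcal C^c)}\lesssim\langle t\rangle^{-1}A[u],\qquad \|\partial u\|_{L^2(\mathcal C^c)}\lesssim\langle t\rangle^{-1/3}A[u].\tag{13}
$$

*Consequently,*

$$
\|\partial u\|_{L^6\cap L^\infty}\lesssim\langle t\rangle^{-1/3}A[u],\qquad \|\mathcal N(u,v)\|_{L^{3/2}\cap L^2}\lesssim\langle t\rangle^{-10/9}A[u]A[v].\tag{14}
$$

*Proof.* For $t<2$, use Sobolev embedding. Assume $t\ge2$.

**Second derivatives.** For any $w$, put $\mathcal R=|\partial w_1|+t|\Box w|$. First let $r\ge t/8$. A second derivative with an angular direction is $O(\mathcal R/t)$, and hence so is $w_{tt}-w_{rr}$. The formulas for $\partial_tSw$ and $\partial_rSw$ then give

$$
tw_{rr}+rw_{tr}=O(\mathcal R),\qquad tw_{tr}+rw_{rr}=O(\mathcal R).
$$

Adding and subtracting, we obtain

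$$
\min(|t-r|,t)\,|\partial^2w|+t|G\partial w|\lesssim\mathcal R\qquad(r\ge t/8).\tag{15}
$$

For $r\le t/4$, the formulas for $\partial Sw$ give

$$
|\nabla_xw_t|\le\tfrac14|\nabla_x^2w|+C\mathcal R/t,\qquad \max(|w_{tt}|,|\Delta_xw|)\le\tfrac1{16}|\nabla_x^2w|+C\mathcal R/t .
$$

Take a cutoff $\chi$ supported in $r\le t/4$ and equal to one on $r\le t/8$. The div–curl identity for $\chi\nabla_xw$ gives $\|\chi\nabla_x^2w\|_{L^2}\le\|\chi\Delta_xw\|_{L^2}+Ct^{-1}\|\nabla_xw\|_{L^2}$. Absorbing the Hessian and using (15), we get

$$
t\|\partial^2w\|_{L^2(\mathcal O)}\lesssim\|\mathcal R\|_{L^2},\qquad \mathcal O=\{|r-t|\ge t/4\}.\tag{16}
$$

**Frequency decomposition.** Split $u$ into smooth dyadic pieces $u^\lambda$, $\lambda=1,\frac12,\frac14,\dots$, where $u^1$ contains all frequencies $\gtrsim1$. Put $w^\lambda=\lambda\nabla_x\Delta_x^{-1}u^\lambda$, so that $u^\lambda=\lambda^{-1}\operatorname{div}_xw^\lambda$.

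Commuting these multipliers with $\Gamma$ gives bounded multipliers with the same supports. Normalize $A[u]=1$. For $v=u^\lambda$ or $w^\lambda$, and $i+j\le3$, we have

$$
\|\nabla_x^j\partial v_i\|_{L^2}+t\|\nabla_x^j\Box v_i\|_{L^2}\lesssim\lambda^{j+1/3}.
$$

Integration along rays and Sobolev embedding on the circle give $r|f|^2\lesssim\|f_1\|_{L^2}\|\nabla_xf_1\|_{L^2}$. Apply this to $\partial u^\lambda$, $\partial w_1^\lambda$ and $t\Box w^\lambda$. With (15), it gives in $\mathcal C$

$$
|\partial u^\lambda|\lesssim\frac{t^{-1/2}\lambda^{5/6}}{1+\lambda|t-r|},\qquad |Gu^\lambda|\lesssim\frac{t^{-1/2}\lambda^{5/6}}{1+\lambda t}.
$$

Summing in $\lambda$ proves (12).

Next, (16) applied to $\nabla_x^jw^\lambda$ gives

$$
\lambda^{-j}\|\nabla_x^j\partial u^\lambda\|_{L^2(\mathcal O)}\lesssim\frac{\lambda^{1/3}}{1+\lambda t}\qquad(j\le2).
$$

Summing with $j=0$ proves the $L^2$ bound in (13). If $x\notin\mathcal C$ and $\lambda\ge1/t$, the ball of radius $1/(4\lambda)$ about $x$ lies in $\mathcal O$. Sobolev embedding on that ball gives $|\partial u^\lambda(x)|\lesssim\lambda^{1/3}/t$. If $\lambda<1/t$, Bernstein's inequality gives $|\partial u^\lambda|\lesssim\lambda^{4/3}$. Summing completes (13).

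**Products.** The first bound in (14) follows by interpolating $\|\partial u\|_{L^2}\lesssim1$ with $\|\partial u\|_{L^\infty}\lesssim t^{-1/2}$. For the second, normalize also $A[v]=1$.

In $\mathcal C$ we have $\mathcal N\lesssim t^{-11/6}\langle t-r\rangle^{-5/6}$, whose $L^{3/2}\cap L^2$ norm there is $O(t^{-7/6})$. Outside $\mathcal C$, (13) bounds each factor by $Ct^{-5/9}$ in $L^3\cap L^4$. ∎

**Lemma 4.** *Let $k^{\mu\nu}(z,\partial U)$ be smooth in $\partial U$, uniformly in $z$. Suppose it vanishes at $\partial U=0$ and satisfies (5). If $|\partial U|\le\delta_0$, $|\partial U_{55}|\le1$ and $|\alpha|\le n\le100$, then*

$$
\begin{aligned}
|k^{\mu\nu}\partial_\mu\partial_\nu u|&\lesssim\mathcal N(\partial u,U),\\
|[\Gamma^\alpha,k^{\mu\nu}\partial_\mu\partial_\nu]U|&\lesssim\mathcal N(U_n,U_{55}),\\
|\Gamma^\alpha(k^{\mu\nu}\partial_\mu\partial_\nu U)|+|[\nabla_x\Gamma^\alpha,k^{\mu\nu}\partial_\mu\partial_\nu]U|&\lesssim\mathcal N(U_n^*,U_{55}).
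\end{aligned}
$$

*Proof.* In each term of the Leibniz expansion, at most one factor is not controlled by $\partial U_{55}$. This proves the bounds outside $\mathcal C$. In $\mathcal C$, use

$$
k^{\mu\nu}\partial_\mu\partial_\nu=k^{\mu\nu}\xi_\mu\xi_\nu\,\partial_t^2+k^{\mu\nu}(G_\mu\partial_\nu-\xi_\mu G_\nu\partial_t).
$$

Since $\partial U=-\xi\otimes\partial_tU+GU$, condition (5) and Taylor's formula give

$$
k^{\mu\nu}\xi_\mu\xi_\nu=\Phi(z,\omega,\partial U)\,GU,\tag{17}
$$

with $\Phi$ smooth in $(\omega,\partial U)$. So every term is at least quadratic and has a factor carrying $G$.

Each $[\Gamma,G_b]$ is a constant combination of the $G_d$, or equals $(\partial_d\omega_b)\partial_t$. The coefficient $\partial_d\omega_b$ and all its $\Gamma$-derivatives are $O(1/t)$ in $\mathcal C$. Thus, after differentiation, one factor is still controlled by $\bar\partial$. The same count of derivatives finishes the proof. ∎

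## 6. Energy estimates

### 6.1. The bootstrap assumption

For a regular solution, define

$$
f_k=\|(\Box U_k,q_k)\|_{[\mathcal H]},\qquad \mathcal A_k=\|\partial U_k\|_{[\mathcal H]}+\langle t\rangle f_k .
$$

Set

$$
Q=-h^{\mu\nu}\partial_\mu\partial_\nu U-(B-\mathrm{Id})^\top q,\qquad R=\varrho^{-1}Q+m^{\mu\nu}\partial_\mu\big((B-\mathrm{Id})\partial_\nu U\big).
$$

By (3) and (4),

$$
\varrho\Box U+q=Q,\qquad R=\varrho^{-1}q+v,\qquad v=m^{\mu\nu}\partial_\mu(B\partial_\nu U)\in\mathcal S .\tag{18}
$$

The last term of $R$ also has the form $k^{\mu\nu}\partial_\mu\partial_\nu U$ and satisfies (5), because its symbol at $\partial U=\xi\otimes v$ contains the factor $m^{\mu\nu}\xi_\mu\xi_\nu$. Under the hypotheses of Lemma 4, we therefore have, for $n\le100$,

$$
|Q_n|+|R_n|\lesssim\mathcal N(U_n^*,U_{55})+|\partial U_{55}||q_n|+|\partial U_n||q_{55}|.\tag{19}
$$

Solving (3) for $q$ gives $|q_n|\lesssim|\partial U_{n+1}|$. Hence we also have the cruder bound

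$$
|Q_n|+|R_n|\lesssim|\partial U_{56}||\partial U_{n+1}|.\tag{20}
$$

Iterating the equation for $\partial_t\partial U$ in Proposition 2 gives

$$
\|\partial U_{101}(0)\|_{[L^2]}\lesssim\|\partial U(0)\|_{117}\lesssim\varepsilon .
$$

Then (8), (18) and (20) give $f_{96}(0)\lesssim\varepsilon^2$. Replacing $\partial_t^2$ by $\Delta_x+\Box$ expresses $\partial U_{96}(0)$ through $\Lambda$-derivatives of $\partial U(0)$ and through $\Box U_{96}(0)$. Since $\|g\|_{\mathcal H}\lesssim\|\langle x\rangle g\|_{L^2}$, we obtain $\mathcal A_{96}(0)\lesssim\varepsilon$. The wave energy inequality in $\mathcal H$ now gives

$$
\mathcal A_k(t)\lesssim\varepsilon+\langle t\rangle f_k(t)+\int_0^tf_k\,ds\qquad(k\le96).\tag{21}
$$

Since $Q$ and $R$ are at least quadratic, all their $\Gamma$-derivatives are continuous in time in $[L^1\cap L^2]$. The same argument therefore shows that every $\mathcal A_k$ is finite and continuous.

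From now on, assume that on $[0,T]$

$$
\mathcal A_{60}(t)\le\delta,\tag{22}
$$

where $\delta$ is small. All constants below are independent of $\delta$ and $T$. Define

$$
\mathcal KV=\langle t\rangle^{-1/2}\langle t-r\rangle^{-5/6}|GV|+\langle t\rangle^{-1}|\partial V| .
$$

Lemma 3 and Sobolev embedding give, uniformly in $z$,

$$
|\partial U_{56}|\lesssim\delta\langle t\rangle^{-1/2},\qquad |q_{55}|\lesssim\delta\langle t\rangle^{-1},\qquad \mathcal N(V,U_{55})\lesssim\delta\,\mathcal KV .\tag{23}
$$

### 6.2. The energy on one leaf

Let $\theta=\exp\int_{-\infty}^{r-t}\langle s\rangle^{-5/3}ds$. Then $\theta\simeq1$ and $\partial_\mu\theta=\langle t-r\rangle^{-5/3}\theta\xi_\mu$. Put

$$
\mathcal P^\mu=\partial_tV\cdot a^{\mu\nu}\partial_\nu V-\tfrac12\delta^\mu_0\,\partial_\lambda V\cdot a^{\lambda\nu}\partial_\nu V,
$$

$$
e[V]=\int\theta\mathcal P^0dx\simeq\|\partial V\|_{L^2_x}^2,\qquad \gamma[V]=\int\langle t-r\rangle^{-5/3}|GV|^2dx .
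$$

Note that

$$
\langle t\rangle\|\mathcal KV\|_{L^2_x}^2\lesssim\gamma[V]+\langle t\rangle^{-1}e[V].\tag{24}
$$

**Lemma 5.** *Under (22), for some $c_0>0$,*

$$
\frac d{dt}e[V]+c_0\gamma[V]\le\int\theta\,\partial_tV\cdot a^{\mu\nu}\partial_\mu\partial_\nu V\,dx+\frac{C\delta}{\langle t\rangle}e[V].
$$

*Proof.* The derivative of $e[V]$ equals the displayed integral plus

$$
\int\theta\Big(\langle t-r\rangle^{-5/3}\xi_\mu\mathcal P^\mu+\partial_tV\cdot(\partial_\mu h^{\mu\nu})\partial_\nu V-\tfrac12\partial_\mu V\cdot(\partial_th^{\mu\nu})\partial_\nu V\Big)dx .
$$

The part $m^{\mu\nu}\varrho$ of $a^{\mu\nu}$ contributes $-\frac12\sum_bG_bV\cdot\varrho G_bV$ to $\xi_\mu\mathcal P^\mu$.

In the terms containing $h$, substitute $\partial_\mu=G_\mu-\xi_\mu\partial_t$. Each resulting term contains $GV$, $Gh$, $h^{\mu\nu}\xi_\mu\xi_\nu$, or $\partial_t(h^{\mu\nu}\xi_\mu\xi_\nu)$. By (17), these terms are $O(|\partial V|\,\mathcal N(V,U_1))$ in $\mathcal C$. The same bound is immediate outside $\mathcal C$.

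By (23) and (24), their integral is at most $C\delta(\gamma[V]+\langle t\rangle^{-1}e[V])$. Absorb the first term. ∎

### 6.3. The highest-order energy, integrated in $z$

Let $N=100$ and

$$
E=\int_Ie[U_N^+]\,dz,\qquad D=\int_I\gamma[U_N^+]\,dz,\qquad K=\|\mathcal KU_N^+\|_{L^2(\Sigma)} .
$$

The extra derivative in $U_N^+$ is purely spatial. This will allow us to integrate the pressure by parts. The missing time derivative is recovered from

$$
|\partial\partial_tu|\lesssim|\partial\nabla_xu|+|\Box u|,\qquad |G\partial_tu|\lesssim|G\nabla_xu|+|\Box u| .
$$

To check the second bound, work modulo $O(|G\nabla_xu|)$. Then $\partial_b\partial_du=-\omega_b\partial_d\partial_tu$. Symmetry in $b,d$ gives $\partial_b\partial_tu=-\omega_b\Delta_xu$, so $G_b\partial_tu=\omega_b\Box u$.

Thus $\mathcal KU_N^*\lesssim\mathcal KU_N^++|\Box U_N|$. By (8), (18), (19) and (23),

$$
\|(q_N,\Box U_N)\|_{L^2(\Sigma)}\lesssim\delta K+\delta\|(q_N,\Box U_N)\|_{L^2(\Sigma)} .
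$$

Absorbing the last term gives

$$
\|(q_N,\Box U_N)\|_{L^2(\Sigma)}\lesssim\delta K,\qquad \|\mathcal KU_N^*\|_{L^2(\Sigma)}\lesssim K.\tag{25}
$$

Let $Z=\Gamma^\alpha$ or $\partial_b\Gamma^\alpha$, with $|\alpha|\le N$, and let $V=ZU$. Apply $Z$ to the first equation of (3), with each $S$ replaced by $S+2$. Since $\Box S=(S+2)\Box$, Lemma 4 gives

$$
a^{\mu\nu}\partial_\mu\partial_\nu V+B^\top Zq=F,\qquad |F|\lesssim\mathcal N(U_N^*,U_{55})+|q_N|+|\partial U_N^+||q_{55}| .
$$

Hence $\|F\|_{L^2(\Sigma)}\lesssim\delta K$. If $Z=\Gamma^\alpha$, then $Zq$ obeys the same bound.

If $Z=\partial_b\Gamma^\alpha$, put $\pi=Zp$. This is a linear combination of entries of $q_N^h$. It vanishes at the free ends, and $|Zq-\nabla\pi|\lesssim|q_N|$.

We have $\partial_tV=Z'\partial_tU$, where $Z'$ is $Z$ with $S$ replaced by $S+1$. So (9) gives $|\operatorname{div}(B\partial_tV)|\lesssim|\partial U_N^+|$. Integration by parts produces no boundary terms, and therefore

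$$
\Big|\int_\Sigma\theta\,B\partial_tV\cdot\nabla\pi\Big|=\Big|\int_\Sigma\pi\operatorname{div}(\theta B\partial_tV)\Big|\lesssim\delta KE^{1/2}.
$$

By (24), $KE^{1/2}\lesssim D+\langle t\rangle^{-1}E$. Summing Lemma 5 over $Z$ and integrating in $z$ gives

$$
E'+\tfrac12c_0D\le C\delta\langle t\rangle^{-1}E .\tag{26}
$$

### 6.4. An energy bound uniform in $z$

We first bound $\eta$ and $q^h$ on each leaf. The constraint is

$$
\partial_z\eta=-\operatorname{div}_x\phi+\det\nabla_x\phi .
$$

We have $\mathcal K(fg)\le|f|\mathcal Kg+|g|\mathcal Kf$, and (23) gives $\mathcal KU_{55}\lesssim\langle t\rangle^{-1}$. It follows that $\mathcal K\partial_z\eta_{99}\lesssim\mathcal KU_{100}$ and $|\partial\partial_z\eta_{99}|\lesssim|\partial U_{100}|$. Sobolev embedding in $z$, (6) and (25) now give

$$
\|\mathcal K\eta_{99}\|_{L^\infty_zL^2_x}\lesssim K,\qquad \|\partial\eta_{99}\|_{L^\infty_zL^2_x}\lesssim E^{1/2},\qquad \|q^h_{98}\|_{L^\infty_zL^2_x}\lesssim\delta K.\tag{27}
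$$

Let $\tilde a^{\mu\nu}$ be the horizontal $2\times2$ block of $a^{\mu\nu}$. Let $\tilde h^{\mu\nu}$ be the first two entries of the third column of $h^{\mu\nu}$. The horizontal equations are

$$
\tilde a^{\mu\nu}\partial_\mu\partial_\nu\phi=-\tilde h^{\mu\nu}\partial_\mu\partial_\nu\eta-c^\top q^h .\tag{28}
$$

They do not contain $q^3$. For $|\alpha|\le98$, commuting as before and using Lemma 4 and (23) gives

$$
|\tilde a^{\mu\nu}\partial_\mu\partial_\nu\Gamma^\alpha\phi|\lesssim\delta\,\mathcal K\phi_{98}+\delta\,\mathcal K\eta_{99}+|q^h_{98}| .
$$

Fix $z$ outside a null set and apply Lemma 5 to $V=(\Gamma^\alpha\phi,0)$. Write $e_z,\gamma_z$ for the sums over $|\alpha|\le98$. By (27) and (24),

$$
\begin{aligned}
e_z'+c_0\gamma_z&\le C\delta\big(\|\mathcal K\phi_{98}\|_{L^2_x}+K\big)e_z^{1/2}+C\delta\langle t\rangle^{-1}e_z\\
&\le C\delta\big(\gamma_z+D+\langle t\rangle^{-1}(e_z+E)\big).
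\end{aligned}
$$

Add (26) and absorb $\gamma_z+D$. Gronwall's inequality gives $E+e_z\lesssim\varepsilon^2\langle t\rangle^{C\delta}$, uniformly in $z$. Together with (27), this shows that for small $\delta$

$$
\|\partial U_{98}(t)\|_{[L^2]}\lesssim\varepsilon\langle t\rangle^{1/18}.\tag{29}
$$

## 7. Proof of the Theorem

### Closing the bootstrap

By (8) and (18),

$$
f_k\lesssim\|(Q_{k+1},R_{k+1})\|_{[L^{3/2}\cap L^2]} .
$$

We estimate the right side in two ways, always placing the low-order factor in $L^\infty_z$.

First, (20), the first bound in (14), and (29) give $f_{96}\lesssim\delta\varepsilon\langle t\rangle^{-1/3+1/18}$. By (21),

$$
\mathcal A_{96}\lesssim\varepsilon\langle t\rangle^{13/18}.
$$

Second, use (19) with $n=k+1$. By (14), the null form contributes at most $C\delta\langle t\rangle^{-10/9}\mathcal A_{k+5}$. In the other two terms, put $q$ in $L^2_x$ and $\partial U$ in $L^6_x\cap L^\infty_x$. They contribute at most $C\delta\langle t\rangle^{-4/3}\mathcal A_{k+4}$. Hence

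$$
f_k\lesssim\delta\langle t\rangle^{-10/9}\mathcal A_{k+5}\qquad(k\le91).\tag{30}
$$

Each use of (30) and (21) costs five derivatives and gains a factor $\langle t\rangle^{-1/9}$:

$$
\mathcal A_{96-5j}\lesssim\varepsilon\langle t\rangle^{(13-2j)/18},\qquad 0\le j\le6 .
$$

In particular, $\mathcal A_{66}\lesssim\varepsilon\langle t\rangle^{1/18}$. One more use gives

$$
f_{60}\lesssim\delta\varepsilon\langle t\rangle^{-19/18},\qquad \mathcal A_{60}\le C_*\varepsilon,\tag{31}
$$

with $C_*$ independent of $\delta$ and $T$. Enlarge $C_*$ so that $\mathcal A_{60}(0)\le C_*\varepsilon$. Take $\delta=2C_*\varepsilon$ and $\varepsilon_*$ small. By continuity, (31) holds throughout the lifespan.

Since $x\cdot\nabla_x=S-t\partial_t$, we have $\|\partial U(t)\|_{21}\lesssim\varepsilon\langle t\rangle^{21}$. Also $\|\partial U\|_{L^\infty}\le\delta_0/2$. Proposition 2 therefore extends the solution for all time. Statement (a) follows from (23) and (31).

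### Scattering

By (31),

$$
\int_t^\infty\|\Box U\|_{[H^{60}]}\,ds\lesssim\varepsilon^2\langle t\rangle^{-1/18}.
$$

Duhamel's formula from $t=\infty$ gives a free wave $U^\infty$ with the estimate in (b).

Let $\Pi$ be the orthogonal projection onto $\mathcal G$. It commutes with horizontal Fourier multipliers, so $\sum_\mu\|\Pi\partial_\mu U^\infty\|_{L^2}^2$ is conserved. This quantity tends to zero, by (4) and $\|B-\mathrm{Id}\|_{L^\infty}\to0$. Hence $\partial_\mu U^\infty\in\mathcal S$, which proves (b).

### Smoothness in each layer

Fix $T$. Let $\mathcal Z^m$ be the class of functions $g$ on $[0,T]\times\mathbb R^2\times I'$ such that $\partial^\alpha\partial_z^jg\in L^\infty_{t,z}L^2_x$ for all $\alpha$ and all $j\le m$. We know that $U\in\mathcal Z^0$.

Suppose $U\in\mathcal Z^m$. Since $\rho$ is constant on $I'$, (3) gives $q\in\mathcal Z^m$. The identities $\partial_z\eta=J-1$ and $\partial_zq^h=\nabla_xq^3$ then give $\eta,q^h\in\mathcal Z^{m+1}$.

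Apply $\partial_z^m$ to (28) and take a difference quotient in $z$. The quotient $\psi$ of $\partial_z^m\phi$ solves

$$
\tilde a^{\mu\nu}\partial_\mu\partial_\nu\psi+\beta^\mu\partial_\mu\psi=g .
$$

Uniformly in the step size, all $(t,x)$-derivatives of the coefficients are bounded, $g$ is bounded in $\mathcal Z^0$, and the data are bounded in every $L^\infty_zH^k_x$. Linear hyperbolic energy estimates on each leaf bound $\psi$ in $\mathcal Z^0$. Thus $\phi\in\mathcal Z^{m+1}$, and induction proves (c). ∎

### Proof of the Corollary

On each leaf, $x\mapsto x-\phi$ is a diffeomorphism. The map $(x,z)\mapsto(x,z+\eta)$ is bi-Lipschitz onto its image, because $1+\partial_z\eta=J$ is close to one. By (c), both maps are smooth in each phase.

Reversing §2.1 therefore gives a volume-preserving solution of (2), and hence a solution of (1). The leaves are material surfaces tangent to the $\mathbf F_j$. Since $\eta$ and $p$ are continuous in $z$, the two phases share the same interface and the same pressure on it. At a free end, $p=0$.

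Up to the fixed linear normalization, the velocity and the perturbation of $\mathbf F$ are linear combinations of the $\mathsf T\partial_\mu U$, and

$$
f=\eta|_{z=0}=\int_{-1}^0(J-1)\,dz .
$$

The decay now follows from (a). ∎
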